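# The spectrum of the Dirichlet $p$-Laplacian need not be discrete, or even countable

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p\in(1,\infty)$ with $p\ne2$ we construct a bounded planar domain on which the spectrum of the Dirichlet $p$-Laplacian is not discrete. For $p>2$ the eigenvalues accumulate at the second eigenvalue. For $p<2$ the spectrum contains a Cantor set. Both constructions work in every dimension $N\ge2$, provided $p\neq N$.

## 1. Introduction

For a bounded open set $\Omega\subset\mathbb R^N$, let $\sigma_p(\Omega)$ be the set of $\lambda$ for which
$$-\Delta_pv=\lambda|v|^{p-2}v,\qquad v\in W_0^{1,p}(\Omega),$$
has a nonzero solution. It is the closed set of critical values of $R(v)=\|\nabla v\|_p^p/\|v\|_p^p$. On a domain the first eigenvalue is isolated [L1], so there is a second eigenvalue [AT]. By [B1, Proposition 4.2],
$$\lambda_2(\Omega)=\inf_{v^\pm\neq0}J(v),\qquad J(v)=\max\{R(v^+),R(v^-)\}.\tag{1.1}$$

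For $p\neq2$ and $N\ge2$ it is a long-standing problem whether $\sigma_p(\Omega)$ is discrete, or at least countable; see Lindqvist [L2, p. 194] and the history in [B2]. Even the isolation of $\lambda_2$ has been open. Bobkov and Galimov [BG, Remark 3.4] assume it in order to conclude that their inverse iteration finds $\lambda_2$.

The closest known results are these.

* Binding and Rynne [BR] obtained any finite number of eigenvalues outside the Ljusternik–Schnirelmann (LS) sequence, for periodic or Neumann problems with a weight or a potential.
* Brasco and Franzina [BF] obtained a non-discrete spectrum for a different problem, with an $L^q$ constraint, $q<p$, on disconnected sets.
* Bobkov [B2] found a non-LS eigenvalue of the Dirichlet $p$-Laplacian on nearly square rectangles, for $p>2$ close to $2$. He records that neither discreteness nor countability is known.
* On finite graphs the spectrum is always finite, by Colbrook [C].

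We answer all three questions in the negative.

**Theorem A.** *Let $N\ge2$, $p>2$ and $p\ne N$. There is a bounded domain $\Omega\subset\mathbb R^N$ with a strictly decreasing sequence of eigenvalues converging to $\lambda_2(\Omega)$. It is a spherical shell from which a closed subset of a concentric sphere has been removed.*

**Theorem B.** *Let $N\ge2$ and $1<p<2$. There is a bounded domain $\Omega\subset\mathbb R^N$ such that $\sigma_p(\Omega)$ is uncountable, and hence contains a Cantor set.*

**Corollary C.** *For $N,p$ as in either theorem, there are a shell $A$ and a number $\Lambda$ such that, for every $n$, some $C^\infty$ domain $\Omega\subset A$ has at least $n$ distinct non-LS eigenvalues below $\Lambda$.*

The domains in Theorems A and B are not smooth. We do not decide discreteness on smooth domains, and we do not cover $p=N\ge3$.

**The ideas.** For $p>2$ we place a Dirichlet screen on the nodal sphere of a radial eigenfunction $u$, a geometry used for the Laplacian in [HHN]. As the screen grows, $u$ becomes a local minimizer of $J$. A nonzero cubic term makes this happen before $u$ becomes the global minimizer, so a second local minimum appears. We freeze that minimum by a sieve of codimension two. The $p$-energy sees the sieve, but the linearized problem does not, so the step can be repeated.

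For $p<2$ the situation is reversed: a potential which is negligible for the $p$-energy can stabilize an unstable eigenfunction. This splits a local maximum of a reduced functional into two. We iterate the splitting, replacing potentials by small holes as in [CM].

## 2. Standard tools

For a vector or scalar $X$ put $W(X)=|X|^p/p$ and
$$\mathsf A(X,\tilde X)[Y]=2\int_0^1(1-s)\,D^2W\big((1-s)X+s\tilde X\big)[Y,Y]\,ds\asymp(|X|+|\tilde X|)^{p-2}|Y|^2 .$$
For $p<2$ we let $\mathsf A(0,0)[Y]$ be $+\infty$ if $Y\ne0$, and $0$ if $Y=0$. Then
$$B(X,\tilde X):=W(\tilde X)-W(X)-DW(X)\cdot(\tilde X-X)=\tfrac12\mathsf A(X,\tilde X)[\tilde X-X].$$
We use the following facts.

**(F1)** Let $v\in W_0^{1,p}(\Omega)$ solve $-\Delta_pv+U|v|^{p-2}v=0$, with $U$ bounded and $U\ge-C$. Extended by zero, $v^\pm$ satisfy $-\Delta_pv^\pm\le C(v^\pm)^{p-1}$ in $\mathbb R^N$. Hence $\|v\|_\infty\le C'\|v\|_p$, and each nodal domain has measure at least $1/C'$, where $C'=C'(C,N,p)$. The strong maximum principle holds.

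**(F2)** Bounded solutions of $\Delta_pv=\operatorname{div}F$, with $F$ Hölder continuous, satisfy interior $C^{1,\beta}$ estimates [Li]. Taking a Newtonian potential, this applies to $\Delta_pv=f$ when $\int_{B_r}|f|\le Cr^{N-1+\varepsilon}$ on all balls.

**(F3)** If $v_n\rightharpoonup v$ in $W^{1,p}$ and $\Delta_pv_n$ is locally bounded in measures, then $\nabla v_n\to\nabla v$ in measure [BM].

**(F4)** If $X_n,\tilde X_n\to X$ in measure and $Y_n\rightharpoonup Y$ in $L^1$, then $\liminf\int\mathsf A(X_n,\tilde X_n)[Y_n]\ge\int\mathsf A(X,X)[Y]$ [I].

Sections 3 and 4 are independent, and each has its own notation.

## 3. Proof of Theorem A

### 3.1. The radial eigenfunction and its linearization

Choose $a<1<b$ so that the shells $\{a<r<1\}$ and $\{1<r<b\}$ have the same first eigenvalue $\lambda$. Gluing multiples of their first eigenfunctions gives a radial eigenfunction $u$ on $A=\{a<r<b\}$. It is negative inside the unit sphere $S$, positive outside, and we normalize $u_r=1$ on $S$.

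Use coordinates $(y,\omega)$ with $r=e^{\sqrt{p-1}\,y}$ and $\omega\in S$. A prime denotes $\partial_y$, and $D=(\partial_y,\nabla_S)$. Up to a positive factor, $\int(|\nabla v|^p-\lambda|v|^p)\,dx$ equals
$$\mathcal F(v)=\frac1p\int\Big[r^{N-p}\Big(\frac{v'^2}{p-1}+|\nabla_Sv|^2\Big)^{p/2}-\lambda r^N|v|^p\Big]dy\,d\omega .$$
Its second variation at $u$ is
$$Q(\phi)=\int(\rho|D\phi|^2-\gamma\phi^2)\,dy\,d\omega,\qquad \rho=r^{N-2}|u_r|^{p-2},\quad\gamma=(p-1)\lambda r^N|u|^{p-2}.$$
The equation for $u$ reads
$$(\rho u')'=(p-1)\rho u''+(N-p)\sqrt{p-1}\,\rho u'=-\gamma u.$$
So $u'$ has exactly two zeros $y_-<0<y_+$. Near them
$$\rho\asymp|y-y_\pm|^\alpha,\qquad |u'|\asymp|y-y_\pm|^{1-\alpha},\qquad\alpha=\frac{p-2}{p-1}<1,$$
and $\rho u''$ is Lipschitz and nonzero. Elsewhere $\rho$ is positive and $C^2$. The hypothesis $p\ne N$ enters only through
$$\rho(0)=1,\qquad\rho'(0)=\frac{N-p}{\sqrt{p-1}}\ne0.\tag{3.1}$$

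Let $H$ be the completion of $C_c^\infty(A)$ for $\|\phi\|_H^2=\int\rho|D\phi|^2$. Since $1/\rho\in L^1$, we have $\sup_y\|\phi(y,\cdot)\|_{L^2(S)}\le C\|\phi\|_H$, and $H$ embeds compactly in $L^2$. Note that $Q(u,\chi)=0$ and $Q(u^+,\chi)=-u'(0)\int_S\chi$ for $\chi\in H$.

If $\phi=0$ on $S$, then $Q(\phi)=\int\rho u^2|D(\phi/u)|^2\ge0$, with equality only on $\operatorname{span}(u^+,u^-)$. Hence each mean-zero $f\in H^{1/2}(S)$ has a unique $Q$-minimizing extension $Ef$ with zero spherical means. We write $Q(Ef)=\langle\Lambda f,f\rangle$. Thus $-\Lambda f$ is the jump of $(Ef)'$ across $S$. (For $p=2$, this operator is related to the stability of nodal partitions in [BCCM].)

On spherical harmonics of degree $k$, the operator $\Lambda$ is multiplication by a number $\Lambda_k$, and $\Lambda_1<\Lambda_2<\dots\to\infty$. Moreover
$$\Lambda_1<0.$$
Indeed, $u_r\omega_1=\partial u/\partial x_1$ solves the linearized equation for $y_-<y<y_+$. Its extension by zero lies in $H$ and has $Q=0$. It is not a minimizing extension, since its flux jumps at $y_\pm$.

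Let $\theta=\arccos\omega_1$. A **screen** is a set $K\subset S$ defined by requiring $\theta$ to lie in a finite union of nondegenerate closed intervals. Let $H_K=\{\phi\in H:\phi=0\text{ on }K\}$ and
$$\mu(K)=\min\Big\{\langle\Lambda f,f\rangle:\ f=0\text{ on }K,\ \int_Sf=0,\ \int_Sf^2=1\Big\},\qquad\mu(S)=+\infty .$$
If $\mu(K)=0$ and $f$ is a minimizer, there is a unique $c$ such that $\phi=Ef+cu^+$ satisfies $Q(\phi,\cdot)=0$ on $H_K$. We call $\phi$ a **mode** of $K$.

The modes of all screens form a bounded subset of $H$. The bound on $Ef$ follows from $\langle\Lambda f,f\rangle=0$ and compactness. The bound on $c$ follows by testing with $|Ef|$.

For $K\ne S$ we also use $\zeta=u^++\varepsilon\zeta_0\in H_K$, where $\zeta_0\ge0$ is a small smooth bump at a point of $S\setminus K$. For small $\varepsilon>0$,
$$\zeta\ge0,\qquad Q(\zeta)<0,\qquad Q(\zeta,u^+)\ne0.\tag{3.2}$$

### 3.2. Barriers and wells

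For sign-changing $v$ put
$$\hat v=\frac{v^+}{\|v^+\|_p}-\frac{v^-}{\|v^-\|_p},\qquad\mathsf d(v)=\min_\pm\|\hat v\pm\hat u\|_p .$$
As a function of $\hat v\in L^p$, $J$ has compact sublevel sets. Call $K$ **rigid** if $J(v)\le\lambda$ implies $\mathsf d(v)=0$ for $v\in W_0^{1,p}(A\setminus K)$. The full sphere $S$ is rigid.

**Lemma 1.** *Let $K\ne S$ and $\mu(K)>0$. There are $\delta,\beta>0$ such that, on $W_0^{1,p}(A\setminus K)$, we have $J>\lambda$ where $0<\mathsf d\le2\delta$, and*
$$J\ge\lambda+\beta\quad\text{where }\delta\le\mathsf d\le2\delta.\tag{3.3}$$

*Proof.* The second claim follows from the first by compactness. Suppose $J(v_n)\le\lambda$ and $\hat u\ne\hat v_n\to\hat u$ in $L^p$. By uniform convexity, both parts of $\hat v_n$ converge in $W^{1,p}$. By (3.2) we may rescale the two parts so that $h_n=v_n-u\to0$ in $W^{1,p}$ and
$$Q(\zeta,h_n)=0,\qquad\int uh_n=0.\tag{3.4}$$
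Then $h_n\ne0$ and $\mathcal F(u+h_n)\le0$.

We have the inequalities
$$B(\nabla u,\nabla u+\nabla h)\ge c(\rho|Dh|^2+|\nabla h|^p),$$
$$\big|B(u,u+h)-\tfrac{p-1}2|u|^{p-2}h^2\big|\le\varepsilon h^2+C_\varepsilon|h|^p,\qquad\|h\|_p^p\le\varepsilon\|\nabla h\|_p^p+C_\varepsilon\|h\|_2^p .$$
They give $\|h_n\|_H^2+\|\nabla h_n\|_p^p\le C\|h_n\|_2^2$, and then $\|h_n\|_p^p=o(\|h_n\|_2^2)$. By (F4), a weak limit $\phi\in H_K$ of $h_n/\|h_n\|_2$ is nonzero, satisfies (3.4), and has $Q(\phi)\le0$.

Choose $s$ so that $\phi+s\zeta$ has mean zero on $S$. Then
$$\mu(K)\int_S(\phi+s\zeta)^2\le Q(\phi+s\zeta)=Q(\phi)+s^2Q(\zeta).$$
This forces $s=0$ and $\phi\in\operatorname{span}(u^+,u^-)$. Now (3.4) gives $\phi=0$, a contradiction. ∎

The next proof is a topological form of the balancing step in [BG].

**Lemma 2.** *Let $\Omega\subset A$ be open. Suppose that (3.3) holds on $W_0^{1,p}(\Omega)$ and that $m=\inf\{J:\mathsf d\ge\delta\}<\lambda+\beta$. Then $m\in\sigma_p(\Omega)$.*

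*Proof.* For $v\neq0$, let $Gv$ minimize $\|\nabla w\|_p$ on the hyperplane $\int|v|^{p-2}vw=\int|v|^p$. It is a positive multiple of $(-\Delta_p)^{-1}(|v|^{p-2}v)$. So $G$ is continuous, preserves nonnegative and nonpositive functions, and fixes exactly the eigenfunctions. On the hyperplane, $\|w\|_p\ge\|v\|_p$.

Let $v$ attain $m$. For $(t,s)\in[0,1]^2$ put
$$v_s=(1-s)v^+-sv^-,\qquad V(t,s)=(1-t)v_s+tGv_s .$$
Then $R(V)\le m$. If $m$ is not an eigenvalue, then $R(V(1,s))<m$ for all $s$. Choose $\varepsilon>0$ with $R(V(1,\cdot))+\varepsilon<m$ and $m+\varepsilon<\lambda+\beta$.

The closed sets
$$F_\pm=\big\{(t,s):\|\nabla V^\pm\|_p^p\ge(R(V)+\varepsilon)\|V^\pm\|_p^p\big\}$$
are disjoint, with $F_-\supset\{s=0\}$ and $F_+\supset\{s=1\}$. A regular level set of a smooth function separating them contains an arc from $\{t=0\}$ to $\{t=1\}$.

Along this arc $V$ changes sign and $J(V)<R(V)+\varepsilon<\lambda+\beta$. The arc starts with $\mathsf d=\mathsf d(v)>2\delta$. It ends with $J<m$, hence with $\mathsf d<\delta$. This contradicts (3.3). ∎

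### 3.3. The cubic term

To expand $\mathcal F$ to third order we must let the critical spheres $\{y=y_\pm\}$ move. Fix $Z=\{|y|<y_0\}$ with $2y_0<|y_\pm|$.

A **variation** is a pair $z=(\xi,w)$ of the following kind. The function $\xi\in C^1$ is supported in a fixed small neighbourhood of the critical spheres. The function $w$ is Lipschitz, vanishes on $\partial A$, and satisfies $|w'|\le C|u'|$. For small $z$ define
$$v_z\big(y-\xi(y,\omega),\omega\big)=u(y)+w(y,\omega),\qquad\phi_z=w+\xi u' .$$
We claim that, on each finite-dimensional space of variations,
$$\mathcal F(v_z)=\tfrac12Q(\phi_z)+T(z)+o(|z|^3),\tag{3.5}$$
where $T=T_{\rm in}+T_{\rm out}$ is an $O(N)$-invariant cubic form. The proof also applies to the integral over $\{y>0\}$, with an additional boundary term linear in $w|_S$.

*In $Z$.* Here $v_z=u+w$, and Taylor's formula gives
$$T_{\rm in}=\frac{p-2}2\int_Z\Big[\frac\rho{u'}\,\mathcal C(Dw)-\frac{\gamma}{3u}w^3\Big],\qquad\mathcal C(Dw)=\tfrac13w'^3+w'|\nabla_Sw|^2.$$
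The error is $o(\|Dw\|_{L^3(Z)}^3+\|w\|_\infty^3)$ as $\|w\|_{W^{1,\infty}}\to0$. For $p<3$ we use here that the remainder of $|u+w|^p$ after second order is at most $C|u|^{p-3}|w|^3$, and that $|u|^{p-3}\in L^1$.

*Outside $Z$.* Change variables by $y\mapsto y-\xi$. Then
$$v_z'=\frac{u'+w'}{1-\xi'}=u'\,(1+O(|z|)),\qquad\nabla_Sv_z=\nabla_Sw+v_z'\nabla_S\xi=O(|z|).$$
Choose $q\in(3,4]$ with $\min(p,4)\le q<2p-1$. For bounded $X,Y$,
$$(X^2+Y^2)^{p/2}=|X|^p+\tfrac p2|X|^{p-2}Y^2+O\big((1+|X|^{p-q})|Y|^q\big).$$
Since $|u'|^{p-q}\in L^1$, the error integrates to $O(|z|^q)$. The other terms are smooth in $z$ with bounded derivatives. This gives an expansion to third order. Its cubic part $T_{\rm out}$ is continuous for the norm
$$\|\xi\|_{C^1}+\sup_{A\setminus Z}\big(|w|+|\nabla_Sw|+|w'/u'|\big).\tag{3.6}$$

To identify the lower-order terms, put $x=|y-y_\pm|+|t|$. Near the critical spheres, $|D(v_{tz}-u)|\le C|t|x^{-\alpha}$ and $|Du|+|Dv_{tz}|\le Cx^{1-\alpha}$. Hence $t^{-2}B(\nabla u,\nabla v_{tz})\le C|y-y_\pm|^{-\alpha}$. Dominated convergence gives the quadratic term $\frac12Q(\phi_z)$, and (3.5) follows.

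*Solutions as variations.* Let $\phi\in H$ solve the linearized equation off $S$. Apply Caccioppoli's inequality to rotational difference quotients, using $\|\chi\|_2\le\varepsilon\|\chi\|_H+C_\varepsilon\|\rho^{1/2}\chi\|_2$. This bounds all angular derivatives of $\phi$ away from $S$, in $H$ and hence uniformly. The equation then shows that $\rho\phi'$ and its angular derivatives are Lipschitz there.

Let $\xi$ equal $\rho\phi'(y_\pm,\omega)/\rho u''(y_\pm)$ times a fixed radial cutoff near $y_\pm$, and let $w=\phi-\xi u'$. Then $\rho w'=O(|y-y_\pm|)$, so (3.6) is at most $C\|\phi\|_2$. With this choice of $z$ we write $T(\phi)$. It is defined whenever $\phi$ is bounded and $D\phi\in L^3(Z)$.

If such a $\phi$ is Lipschitz in $Z$, with one-sided derivatives $\phi'_\pm$ on $S$, then
$$dT(\phi)[u^+]=-\frac{p-2}2\int_S\phi\,\phi'_+ .\tag{3.7}$$
To see this, note that the variation $(t\xi,(1+c)tw+cu)$ produces the function $(1+c)v_{tz}$. Compare coefficients of $ct^2$ in (3.5) on $\{y>0\}$. With $Q^+$ the part of $Q$ over that set,
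$$Q^+(\phi,w)+dT(\phi)[u^+]=\tfrac p2Q^+(\phi).$$
The equation for $\phi$ gives $Q^+(\phi,w)=Q^+(\phi)=-\int_S\phi\phi'_+$, which proves (3.7).

*Estimates for modes.* Let $\phi$ be a mode of $K$ and $\psi=\rho^{1/2}\phi$. In $\{|y|<2y_0\}\setminus K$ it satisfies $(\partial_y^2+\Delta_S)\psi=q_0(y)\psi$, with $q_0$ bounded. Let $\psi^e,\psi^o$ be its even and odd parts in $y$. The function $|\psi|$ is a subsolution across $K$, and $\psi^o$ vanishes on all of $S$. So, **uniformly in $K$**,
$$\sup_Z\big(|\psi|+|y||D\psi|\big)+\|\psi^o\|_{C^{1,1/2}(\overline Z)}\le C.\tag{3.8}$$

Let $(\varrho,\vartheta)$ be polar coordinates in the $(y,\theta)$-plane about an edge of $K$, with $K$ at $\vartheta=\pm\pi$. The barrier $\varrho^{2/5}\cos(9\vartheta/20)$ and rescaled gradient estimates give
$$|\phi|\le C_K\varrho^{2/5},\qquad|D\phi|\le C_K\varrho^{-3/5}.\tag{3.9}$$
Thus $D\phi\in L^3(Z)$ and $T(\phi)$ is defined.

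**Lemma 3.** *If $K$ has a mode $\phi$ with $T(\phi)\ne0$, then $\inf J<\lambda$ on $W_0^{1,p}(A\setminus K)$.*

*Proof.* Cut $\phi$ off at distance $|t|^{3/2}$ from the edges, obtaining $\phi_t$. By (3.9),
$$\|\phi_t-\phi\|_H^2=o(|t|),\qquad\|tD\phi_t\|_{L^\infty(Z)}\to0,\qquad D\phi_t\to D\phi\ \text{ in }L^3(Z).$$
Let $v_{t,s}$ be produced by the variation corresponding to $t\phi_t+s\zeta$. Since $Q(\phi,\cdot)=0$ on $H_K$, the expansions above give
$$\mathcal F(v_{t,s})=\tfrac12s^2Q(\zeta)+t^3T(\phi)+o(s^2+|t|^3).$$
Fix a small $s_0>0$. Then $\mathcal F(v_{t,s})<0$ for $|s|\le s_0$ and all small $t$ with $tT(\phi)<0$. Also $\mathcal F(u\pm s_0\zeta)<0$.

Since $\zeta\ge0$, the function $(u+s_0\zeta)^-$ vanishes on $S$ and has $\mathcal F\ge0$. Hence $\mathcal F((u+s_0\zeta)^+)<0$. Likewise $\mathcal F((u-s_0\zeta)^-)<0$.

For small $t$ as above, the two open sets $\{s:\mathcal F(v_{t,s}^\pm)<0\}$ are therefore nonempty, and they cover $[-s_0,s_0]$. They must intersect, and at a common point $J<\lambda$. ∎

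Put $g=\rho'/(2\rho)$ and $e=(p-2)/(2u'\rho^{1/2})$. Substitute $\phi=\rho^{-1/2}\psi$ into $T_{\rm in}$ and use that $\mathcal C(D\psi^e)$ is odd in $y$. This gives
$$\begin{aligned}T_{\rm in}(\phi)=\int_Z\Big\{&(e-e(0))\,\mathcal C(D\psi^e)+e\,(\psi^o_y-g\psi)|D\psi^e|^2\\&+2e\,\psi^e_y\,\nabla_S\psi^e\cdot\nabla_S\psi^o+\mathcal R-\frac{(p-2)\gamma}{6u}\phi^3\Big\}.\end{aligned}\tag{3.10}$$
Here $\mathcal R$ is polynomial in $\psi$ and $D\psi^o$, affine in $D\psi^e$, and has bounded coefficients.

**Lemma 4.** *If modes $\phi_n$ of arbitrary screens converge in $H$ to a mode $\phi$, then $T(\phi_n)\to T(\phi)$.*

*Proof.* By (3.8), the first four terms of (3.10) are polynomials of degree at most two in $D\psi_n^e$, with coefficients that are bounded and converge in measure. The last term converges by dominated convergence, and $T_{\rm out}$ is continuous. ∎

### 3.4. Screens with a nonzero cubic term

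A **chain** is an increasing family $(K_s)_{s_0\le s\le s_1}$ of screens, defined by finitely many intervals whose endpoints depend continuously on $s$.

The function $s\mapsto\mu(K_s)\in(-\infty,+\infty]$ is continuous. Lower semicontinuity follows from compactness. Upper semicontinuity follows by logarithmic cutoffs near the edges, which have zero $2$-capacity.

Call a chain **admissible** if

* $\mu(K_{s_0})<0<\mu(K_{s_1})$;
* $K_{s_1}$ is rigid;
* $T(\phi)\ne0$ for every mode $\phi$ of every $K_s$ with $\mu(K_s)=0$.

**Proposition 5.** *An admissible chain exists.*

*Proof.* **Step 1: the limiting cubic form.** On the span of $u^+$ and the extensions of nonconstant spherical harmonics, define
$$T^*(\phi)=T(\phi)+\frac{p-2}{4u'(0)}\int_S\phi\,(\phi'_+-\phi'_-)\big(\phi'_++\phi'_-+g(0)\phi\big).$$
This form is $O(N)$-invariant, so $T^*(E\omega_1)=0$.

For a harmonic $Y$ of degree $k$, the map $\mathbf a\mapsto dT^*(E(\mathbf a\cdot\omega))[EY]$ is a quadratic polynomial which depends equivariantly on $Y$. By Schur's lemma it vanishes if $k\ge3$.

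Finally, (3.7) and (3.1) give
$$dT^*(E\omega_1)[u^+]=\frac{p-2}4\,g(0)\int_S\omega_1^2\ne0.$$

**Step 2: a Robin problem.** Let $P_3=\omega_1^3-\frac3{N+2}\omega_1$. Let $P_4$ be the zonal harmonic of degree four, an even polynomial in $\omega_1$, normalized by $P_4(0)=1$. Put $d_k=\Lambda_k-\Lambda_1>0$. For small $\varepsilon>0$ set
$$f=\omega_1+\varepsilon(P_3+P_4),\qquad\phi=Ef+cu^+ .$$
Then
$$\phi'_+-\phi'_-=-\Lambda_1f+cu'(0)-\varepsilon(d_3P_3+d_4P_4).$$
As a function of $\omega_1\in[-1,1]$, $f$ has one zero, which is simple and $O(\varepsilon)$. Choose $c$ so that the jump vanishes there. Then $cu'(0)=\varepsilon d_4+O(\varepsilon^2)$, and Step 1 gives
$$T^*(\phi)\neq0 .$$
The function
$$\kappa=\frac{\phi'_+-\phi'_-}f=-\Lambda_1+\varepsilon\Big[d_3\Big(\frac3{N+2}-\omega_1^2\Big)+d_4\frac{1-P_4}{\omega_1}\Big]+O(\varepsilon^2)$$
is smooth and positive. With $Q_s(\chi)=Q(\chi)+s\int_S\kappa\chi^2$, we have $Q_1(\phi,\cdot)=0$ on $H$.

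Consider $\Lambda+\kappa$ as a form on mean-zero functions. At $\varepsilon=0$ it is nonnegative, with kernel $\operatorname{span}(\omega_1,\dots,\omega_N)$. Its first-order perturbation on this kernel is diagonal. The first entry is $0$. The others are positive, because $\int\omega_1^2\omega_i^2=\frac13\int\omega_1^4$ for $i\ge2$.

Since $f$ is an exact null vector, for small $\varepsilon$ the form is nonnegative with kernel $\mathbb Rf$. Fix such an $\varepsilon$. The lowest eigenvalue $\mu_s$ of $\Lambda+s\kappa$ then has the sign of $s-1$.

**Step 3: approximation by screens.** Take the points $\theta_j=2\pi j/n$ in $(n^{-1/2},\pi-n^{-1/2})$. For $s\in[\frac12,2]$ let
$$K_s^n=\bigcup_j\{|\theta-\theta_j|\le\varepsilon_j\},\qquad\varepsilon_j=\frac1n\exp\Big(-\frac n{s\kappa(\theta_j)}\Big).$$
Let $s_n\to s$ and $K^n=K^n_{s_n}$. Let $\varrho_j$ be the distance to $(0,\theta_j)$ in the $(y,\theta)$-plane. Put
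$$w_n=\frac{\log^+(\varrho_j/\varepsilon_j)}{\log(1/(n\varepsilon_j))}\quad\text{on }\{\varrho_j<1/n\},$$
and $w_n=1$ elsewhere. Then $w_n=0$ on $K^n$, and
$$|y||Dw_n|\le C/n,\qquad|Dw_n|^2\rightharpoonup s\kappa\,d\omega,\qquad w_n|Dw_n|^2\rightharpoonup\tfrac12s\kappa\,d\omega,\tag{3.11}$$
where the limits are measures on $S$. Thus $Q(w_n\chi)\to Q_s(\chi)$ if $\chi\in H$ is Lipschitz in $Z$.

Now let $\chi\in H_{K^n}$, and work in a meridian plane. Use the Poincaré and trace inequalities in $\{\varrho_j<\varepsilon_j\}$, followed by radial integration. The mean of $\chi^2$ on any circle $\varrho_j=\mathrm{const}\in[\varepsilon_j,1/n]$ is then at most
$$(1+o(1))\frac n{2\pi s\kappa(\theta_j)}\int_{\varrho_j<1/n}|D\chi|^2\,dy\,d\theta .$$
Summing over $j$ and integrating over the meridians gives
$$\int\chi^2|Dw_n|^2\le C\|\chi\|_H^2,\tag{3.12}$$
and also
$$\liminf Q(\chi_n)\ge Q_s(\chi)\quad\text{whenever }H_{K^n}\ni\chi_n\rightharpoonup\chi.\tag{3.13}$$
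For (3.13) we use two further observations. The discs have total measure $o(1)$. Also, the root mean squares of $\chi_n$ on the outer circle and on the arc $\{y=0,\ |\theta-\theta_j|<\pi/n\}$ differ by at most $C\|D\chi_n\|_{L^2(\varrho_j<\pi/n)}$.

It follows that $\mu(K^n)\to\mu_s$.

**Step 4: convergence of the cubic term.** Suppose that $K^n$ has a mode $\phi_n$ for infinitely many $n$. Then $s=1$. Up to a subsequence and a sign, $\phi_n\rightharpoonup\tilde\phi=Ef+\tilde cu^+$.

Apply (3.13) to $w_n\chi+t\phi_n$. It gives $Q_1(\chi)\ge Q_1(\chi+t\tilde\phi)$ for all real $t$ and smooth $\chi$. So $Q_1(\tilde\phi,\cdot)=0$, and therefore $\tilde\phi=\phi$. Also
$$Q(\phi_n-w_n\phi)=Q(w_n\phi)\to0,$$
so $\phi_n-w_n\phi\to0$ in $H$.

Consequently $D\psi_n^e=D\psi^e+\psi^eDw_n+o(1)$ in $L^2(Z)$. By (3.8), $D\psi^o_n\to D\psi^o$ uniformly. We pass to the limit in (3.10).

* In the first term, (3.8) allows us to discard the $o(1)$. The remaining error is $O\big(\int|y|(|Dw_n|+|Dw_n|^3)\big)$, which tends to zero.
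* The third term has no concentration on $S$, because $\nabla_S\psi^o=0$ there.
* The last two terms converge, and so does $T_{\rm out}$.
* In the second term, (3.12) allows us to replace $\psi_n$ by $w_n\psi$ against $|Dw_n|^2$. By (3.11), the limit contains the additional contribution
$$e(0)\int_S\kappa f^2\big(\psi^o_y-\tfrac12g(0)f\big).$$

On $S$ we have $\psi_y^o=\frac12(\phi'_++\phi'_-)+g(0)f$ and $\kappa f=\phi'_+-\phi'_-$. Hence $T(\phi_n)\to T^*(\phi)\neq0$.

For large $n$ we therefore have $\mu(K^n_{1/2})<0<\mu(K^n_2)$, and $T\ne0$ on all modes of the family $(K_s^n)$. Continue this family by widening its intervals until it reaches $S$. The result is an admissible chain. ∎

### 3.5. The induction

Let $(K_s)_{s_0\le s\le s_1}$ be admissible, and let $n\ge1$.

*Creating a well.* Let $s_*$ be the largest zero of $\mu(K_s)$. By Lemma 3 and density, some function with compact support in $A\setminus K_{s_*}$ has $J<\lambda$. Its support also avoids $K_{s_{**}}$ for some $s_{**}>s_*$.

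Take $\delta,\beta$ from Lemma 1 for $K_{s_{**}}$. They work for all larger screens. For $s\ge s_{**}$ put
$$m(s)=\inf\{J(v):v\in W_0^{1,p}(A\setminus K_s),\ \mathsf d(v)\ge\delta\}.$$
Then $m(s_{**})<\lambda<m(s_1)$.

The nondecreasing function $\min(m,\lambda+\beta)$ is continuous. Left continuity follows from compactness. Right continuity holds because a minimizer below $\lambda+\beta$ has $\mathsf d>2\delta$ and can be approximated by compactly supported functions. So we may choose $s'$ with
$$\lambda<m(s')<\min\{\lambda+\beta,\ \lambda+1/n,\ m(s_1)\}.$$
The screen $\hat K_n=K_{s'}$ is rigid, has $\mu>0$, and is not $S$.

*Freezing it.* Let $P$ be a finite union of parallels $\{\theta=\mathrm{const}\}$ in the relative interior of $\hat K_n$. Let $P$ become dense in $\hat K_n$. Any weak limit of functions in $W_0^{1,p}(A\setminus P)$ then vanishes on $\hat K_n$. This follows from Morrey's inequality in the meridian planes, since $p>2$.

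Fix $\beta'$ with $m(s')<\lambda+\beta'<\lambda+\beta$. By compactness there is a choice $P=P_n$ such that, on $W_0^{1,p}(A\setminus P_n)$, (3.3) holds with $\beta'$ and $\inf\{J:\mathsf d\ge\delta\}>\lambda$. Lemma 2 gives
$$A\setminus\hat K_n\subset\Omega\subset A\setminus P_n\quad\Longrightarrow\quad\sigma_p(\Omega)\cap(\lambda,\lambda+1/n)\ne\emptyset\tag{3.14}$$
for every open set $\Omega$.

*Restarting.* Thicken $P_n$ to bands $P_n^\eta\subset\hat K_n$ of width $\eta$. We claim that the chain $(K_s\cup P_n^\eta)_{s_0\le s\le s'}$ is admissible for small $\eta$.

Its last member is $\hat K_n$. Since $P_n$ has zero $2$-capacity, $\mu(K_{s_\eta}\cup P_n^\eta)\to\mu(K_s)$ whenever $\eta\to0$ and $s_\eta\to s$. For the same reason, modes of these screens converge weakly along a subsequence to a mode of $K_s$. The convergence is strong, because $Q$ vanishes on all of them and on the limit. Lemma 4 now proves the claim.

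*The limit.* Start from Proposition 5 and repeat this step for $n=1,2,\dots$. The rigid screens $\hat K_n$ decrease, and $K=\bigcap_n\hat K_n$ contains every $P_n$.

The set $\Omega=A\setminus K$ is a domain, since $K$ is a closed proper subset of $S$. Each compact subset of $\Omega$ avoids some $\hat K_n$, so $J\ge\lambda$ on $W_0^{1,p}(\Omega)$. Since $J(u)=\lambda$, formula (1.1) gives $\lambda_2(\Omega)=\lambda$. Finally, (3.14) applies for every $n$. This proves Theorem A. ∎

## 4. Proof of Theorem B

Now $1<p<2$. All sets and functions in this section are invariant under $O(N-1)$ acting on $(x_2,\dots,x_N)$. By averaging test functions, invariant critical points solve the full Euler–Lagrange equations.

A **ring** of radius $r$ is the orbit of a disc of radius $r$ whose closure lies in the open meridian half-plane. For $N=2$ it is a pair of discs. Inside a fixed bounded set, its $p$-capacity is at most $Cr^{2-p}$.

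### 4.1. A compactness lemma

Let $A$ be a shell centred at the origin. Let $\Omega$ be $A$ minus finitely many disjoint closed rings contained in $A$. Let $v\in W_0^{1,p}(\Omega)$ solve
$$-\Delta_pv+U|v|^{p-2}v=0,\qquad U\in L^\infty .$$
Call $v$ **regular** if its zero set in $\Omega$ is a $C^1$ radial graph $\Gamma$ over the sphere, with $\partial_rv>0$ on $\Gamma$. A **collar** is a region $Z\supset\Gamma$ between two smooth radial graphs, with $\overline Z\subset\Omega\cap\{\partial_rv>0\}$. Put $j=v|\nabla v|^{p-2}\partial_nv$ on $\partial Z$, where $n$ is the outer normal of $Z$.

Let $\tilde v\in W_0^{1,p}(\Omega)$ and $z=\tilde v/v$. Testing the equation with $v|z|^p$ gives Picone's identity (cf. [AH]):
$$\frac1p\int_{\Omega\setminus Z}\big(|\nabla\tilde v|^p+U|\tilde v|^p\big)=\int_{\Omega\setminus Z}B(z\nabla v,\nabla\tilde v)-\int_{\partial Z}j\,W(z).\tag{4.1}$$
It extends from test functions to all $\tilde v$, because $B(X,\tilde X)\ge c|X|^p-C|\tilde X|^p$ bounds $z\nabla v$ in $L^p(\Omega\setminus Z)$.

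For $\phi\in W_0^{1,p}(\Omega)\cap H^1(Z)$ put $\|\phi\|_*=\|\phi\|_{H^1(Z)}+\|\phi\|_p$ and
$$\begin{aligned}Q_{v,\tilde v}(\phi)={}&\int_Z\Big(\mathsf A(\nabla v,\nabla\tilde v)[\nabla\phi]+U\mathsf A(v,\tilde v)[\phi]\Big)\\&+\int_{\Omega\setminus Z}\mathsf A(z\nabla v,\nabla\tilde v)[v\nabla(\phi/v)]-\int_{\partial Z}j\,\mathsf A(1,z)[\phi/v].\end{aligned}$$
Combining (4.1) with Taylor's formula in $Z$ gives the exact identity
$$\int_\Omega\big(|\nabla\tilde v|^p+U|\tilde v|^p\big)=\frac p2\,Q_{v,\tilde v}(\tilde v-v).\tag{4.2}$$

The form $Q_v=Q_{v,v}$ may take the value $+\infty$. Since $v$ solves its own linearized equation, $Q_v$ does not depend on the collar, and $v$ lies in its kernel. If $\phi=0$ on $\Gamma$, shrinking the collar shows that
$$Q_v(\phi)\ge0,\quad\text{with equality only on }\operatorname{span}(v^+,v^-).\tag{4.3}$$

**Lemma 6.** *Let $v$ and $v_n$ be regular solutions on $\Omega$ and $\Omega_n\subset\Omega$, with a common collar $Z$ and potentials $U$ and $U_n\ge-C$. Let $\tilde v_n\in W_0^{1,p}(\Omega_n)$. Assume that*

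* *$U_n\to U$ in measure on $Z$;*
* *$v_n,\tilde v_n\to v$ in $L^p$ and in $W^{1,\infty}(Z)$, and their gradients converge in measure;*
* *$\int(|\nabla\tilde v_n|^p+U_n|\tilde v_n|^p)$ is bounded.*

*If $\|\phi_n\|_*=1$ and $\limsup Q_{v_n,\tilde v_n}(\phi_n)\le0$, then a subsequence converges weakly in $W_0^{1,p}(\Omega)\cap H^1(Z)$ to some $\phi\ne0$ with $Q_v(\phi)\le0$.*

*Proof.* Pass to a weak limit in $H^1(Z)$. Integration along rays gives
$$\int_{Z\cap\{|v_n|<\varepsilon\}}|v_n|^{p-2}\phi_n^2\le C\varepsilon^{p-1}.$$
So $\mathsf A(v_n,\tilde v_n)[\phi_n]$ converges in $L^1(Z)$. The boundary term also converges. Hence the integral over $\Omega_n\setminus Z$ is bounded.

By (4.1), $z_n\nabla v_n$ is bounded in $L^p(\Omega_n\setminus Z)$. Hölder's inequality then bounds $Y_n=v_n\nabla(\phi_n/v_n)$ in that space. Apply (4.1) with $\phi_n$ in place of $\tilde v$, and use $B(X,\tilde X)\le C|\tilde X-X|^p$. This bounds $\phi_n$ in $W_0^{1,p}(\Omega)$. Let $\phi$ be a weak limit.

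Outside $Z$, the functions $\phi_n\nabla v_n/v_n$, extended by zero, are bounded in $L^p$ and converge in measure. So $Y_n\rightharpoonup v\nabla(\phi/v)$. Now (F4), and Fatou's lemma for the term containing $U_n+C$, give $Q_v(\phi)\le0$.

If $\phi=0$, all negative terms tend to zero. Then $\|\nabla\phi_n\|_{L^2(Z)}\to0$, which contradicts $\|\phi_n\|_*=1$. ∎

### 4.2. A radial model

Let $y(r)$ be the radial $p$-harmonic function with $y(1)=0$ and $y_r(1)=1$. We take $u=Lu_*(y/L)$, with $L$ small.

The profile $u_*$ is odd, and $|u_*'|^{p-2}u_*'$ is Lipschitz. On the positive axis its slope is, in turn:

1. equal to $1$ on $[0,1]$;
2. decreasing to $\frac12$ over a short interval;
3. equal to $\frac12$ on an interval of length $\ell$;
4. decreasing to $0$ over a short interval, which ends at $y_1$;
5. zero on a unit interval, called the plateau;
6. negative, and eventually constant, until $u_*$ vanishes.

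The outer zeros of $u$ bound a shell $A$. The function $u$ is a regular solution on $A$, with a bounded potential $U$ which vanishes on $\{|y|<L\}$.

Let $Y$ be an $L^2$-normalized zonal harmonic of degree $k$, and let $\nu=k(k+N-2)$. Then $\frac L{p-1}Q_u\big(f(y/L)Y\big)$ equals
$$q_\nu(f)=\int_{-1}^1f'^2+\int_{|s|>1}|u_*'|^{p-2}u_*^2\big((f/u_*)'\big)^2+\nu L^2\int\beta|u_*'|^{p-2}f^2-f(1)^2-f(-1)^2 .$$
The integrals are in $s=y/L$, and $\beta=((p-1)r^2y_r^2)^{-1}\asymp1$.

For $\nu>0$, finiteness of $q_\nu(f)$ forces $f=0$ on the plateaus. The second integral then has the sharp lower bound $(f(1)^2+f(-1)^2)/I(\ell)$, where
$$I(\ell)=\int_1^{y_1}(u_*')^{2-p}u_*^{-2}.$$
If the short intervals are short enough, then $I(0)<1$. Also $I(\ell_1)>1$ for some large $\ell_1$, since the third piece contributes nearly $2^{p-1}$.

Fix $L$ small. The minimum of $q_N$ under the constraint $f(1)^2+f(-1)^2=1$ is then positive for $\ell=0$ and negative for $\ell=\ell_1$. It is continuous in $\ell$, as one sees by stretching the second and third pieces. Choose $\ell$ at which it is zero, and let $f$ be a minimizer. We obtain:

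**(R)** $Q_u$ is positive definite in each degree $k\ge2$. It is negative definite on the plane spanned by $f(y/L)$ and $f(y/L)\,x_1/r$.

Here $f$ vanishes beyond the plateaus, and $f/u_*$ is bounded for $|s|\geq1$.

For small $\eta>0$, let $g_0$ and $g_1$ be the same positive multiple of the indicators of $\{-2\eta<y<-\eta\}$ and $\{\eta<y<2\eta\}$. Let $g_2=g_1x_1/r$. Put
$$m_i(v)=\int g_i|v|^p,\qquad l_i^v(\phi)=\int g_i|v|^{p-2}v\phi,\qquad\tau(v)=\Big(\frac{m_1}{m_0},\frac{m_2}{m_1}\Big).$$
We choose the multiple so that $m_0(u)=1$.

For a regular solution $v$ and an open set $O$, consider the condition
$$Q_v(\phi)>0\quad\text{if }\phi\ne0,\ \ l_0^v(\phi)=l_1^v(\phi)=0,\ \text{ and either }l_2^v(\phi)=0\text{ or }\phi=0\text{ on }\Gamma\cap O.\tag{4.4}$$
For small $\eta$, it holds for $v=u$ and $O=A$. The second alternative follows from (4.3). For the first, treat each degree separately.

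* In degrees $k\ge2$, use (R).
* The radial component vanishes on a sphere in each of the two thin shells. Use the collar between these spheres, on which $U=0$.
* The component of degree one vanishes on a sphere in $\{\eta\le y\le2\eta\}$. If positivity failed along a sequence $\eta\to0$, Lemma 6 would give a nonzero function of degree one with $Q_u\le0$ that vanishes on $\Gamma$. This contradicts (4.3).

Fix such an $\eta$.

### 4.3. The reduced function

A **medium** is a pair $M=(\Omega,V)$, with $\Omega\subset A$ as in §4.1 and $0\le V\in L^\infty(\Omega)$. Put
$$E_M(v)=\int(|\nabla v|^p+V|v|^p),\qquad R_M=E_M/\|\cdot\|_p^p,$$
with $E_M=+\infty$ off $W_0^{1,p}(\Omega)$. For a small closed $L^p$-ball $\mathcal B$ about $u$, define
$$\Phi_M(\tau)=\min\{R_M(v):v\in\mathcal B,\ m_0(v)=1,\ \tau(v)=\tau\}.$$

Choose smooth functions $\chi_0,\chi_1,\chi_2$, and take $\mathcal B$ so small that the matrix $(\int g_i\chi_j|v|^p)$ is uniformly invertible on $\mathcal B$. Multiplication by $1+\sum s_j\chi_j$ then corrects small errors in the moments $m_i$.

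A minimizer in the interior of $\mathcal B$ solves the equation of §4.1 with
$$U=V-\Phi_M(\tau)+\sum\mu_ig_i,\qquad\sum\mu_im_i(v)=0.$$
Testing with $\chi_jv$ bounds the multipliers $\mu_i$ in terms of $\Phi_M(\tau)$.

Call $(M,\tau)$ **good for $O$** if the minimizer is unique, is interior to $\mathcal B$, is regular with $\Gamma\subset\{|y|<\eta\}$, and satisfies (4.4).

A **seed** of $M$ is a pair $(D,O)$, with $D\subset\mathbb R^2$ bounded and open, such that every $\tau\in\overline D$ is good for $O$ and
$$c:=\max_{\overline D}\Phi_M>\max_{\partial D}\Phi_M .$$
We call $c$ its **level**.

We say that $M_n\to M$ **tamely** at a good point if $\Omega_n\subset\Omega$, the functionals $E_{M_n}$ Gamma-converge to $E_M$ in $L^p$, and the following hold on a fixed neighbourhood of the nodal set $\Gamma$:

* there are no holes;
* $V_n\to V$ in $L^1$;
* $\int_{B_r}V_n\le Cr^{N-1+\varepsilon}$, with $C,\varepsilon>0$ independent of $n$.

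For example, bounded $L^1$-convergence of the potentials on a fixed $\Omega$ is tame at every good point.

**Lemma 7.** *Let $(M,\tau)$ be good for $O$, with minimizer $v$. Let $M_n\to M$ tamely and $\tau_n\to\tau$.*

*(a) We have $\Phi_{M_n}(\tau_n)\to\Phi_M(\tau)$, and $(M_n,\tau_n)$ is good for $O$ for large $n$. The minimizers $v_n$ converge to $v$ as in Lemma 6.*

*(b) Let also $\tilde\tau_n\to\tau$, with minimizers $\tilde v_n$. Suppose that $v_n$ and $\tilde v_n$ are eigenfunctions of $M_n$ with the same eigenvalue, and that $|\tilde v_n|$ is a multiple of $|v_n|$ on $O$. Then $\tilde\tau_n=\tau_n$ for large $n$.*

*Proof.* (a) Gamma-convergence and correction of the moments give convergence of the minima. They also give $L^p$-convergence of any minimizers $v_n$ to $v$. By (F1)–(F3), the gradients converge in measure, and $v_n\to v$ in $C^1$ on a thin collar $Z\subset\{|y|<\eta\}$.

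Outside $Z$, a nodal domain of the wrong sign would have measure tending to zero. This is excluded by (F1). By the strong maximum principle, $v_n$ is regular.

Suppose $\tilde v_n\neq v_n$ is another minimizer. By (4.2), $Q_{v_n,\tilde v_n}(\tilde v_n-v_n)=0$. Apply Lemma 6 to the normalized difference. The limit has $l^v_0=l^v_1=l^v_2=0$, which contradicts (4.4). So the minimizer is unique.

If (4.4) failed for $v_n$, Lemma 6 with $\tilde v_n=v_n$ would show that it fails for $v$. Both alternatives in (4.4) pass to the limit, because $\Gamma_n\to\Gamma$ in $C^1$.

(b) Choose $a_n\to1$ so that $w_n=a_n\tilde v_n^+-\tilde v_n^-$ has the same moments $m_0,m_1$ as $v_n$. Both parts of $\tilde v_n$ have Rayleigh quotient equal to the common eigenvalue. So $Q_{v_n,w_n}(w_n-v_n)=0$ by (4.2). Also $w_n-v_n=0$ on $\Gamma_n\cap O$.

Lemma 6 and (4.4) force $w_n=v_n$ for large $n$. Since $v_n$ and $\tilde v_n$ are $C^1$ with nonzero gradient on the nodal set, $a_n=1$. ∎

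In particular, $\Phi_M$ and the nodal set depend continuously on $\tau$ at good points. A seed persists under perturbations that are tame at all points of $\overline D$, and its level changes arbitrarily little.

**Lemma 8.** *At a good local maximum point $\tau$ of $\Phi_M$, the minimizer $v$ is an eigenfunction of $M$ with eigenvalue $\Phi_M(\tau)$.*

*Proof.* We have $dR_M(v)=\mathbf m\cdot d\tau(v)$ for some $\mathbf m\in\mathbb R^2$. The minimizers at $\tau+t\mathbf m$ converge to $v$ strongly in $W^{1,p}$ as $t\downarrow0$. Correcting their moments back to $\tau$ gives
$$\Phi_M(\tau)\le\Phi_M(\tau+t\mathbf m)-t|\mathbf m|^2+o(t).$$
Hence $\mathbf m=0$. ∎

**Lemma 9.** *Let $U$ be the potential of §4.2 and $c_0=1+\|U\|_\infty$. If $\mathcal B$ is small, the medium $M_0=(A,c_0+U)$ has a seed $(D,A)$.*

*Proof.* Suppose that $\tilde v_n\ne u$ have the same moments as $u$, tend to $u$ in $L^p$, and satisfy $R_{M_0}(\tilde v_n)\le c_0$. They then converge in $W^{1,p}$.

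In $\{|y|<\eta\}$, where $U=0$, replace $\tilde v_n$ by the $p$-harmonic function with the same boundary values. This strictly lowers the left side of (4.2) unless it changes nothing. So the new functions still differ from $u$, and they converge to $u$ in $C^1$ on a collar. Lemma 6 contradicts (4.4). Hence $(M_0,\tau(u))$ is good when $\mathcal B$ is small.

On the plane in (R), dominated convergence gives $Q_{u,u+\phi}(\phi)=Q_u(\phi)+o(|\phi|^2)$. So $R_{M_0}(u+\phi)<c_0$ for small $\phi\ne0$ in that plane.

The differential $d\tau(u)$ is injective on the plane. Otherwise some $\phi-cu$ would have $l_0^u=l_1^u=l_2^u=0$ and $Q_u<0$. It follows that $\tau(u)$ is a strict local maximum of $\Phi_{M_0}$. Take for $D$ a small disc about it. ∎

### 4.4. Doubling the seeds

**Proposition 10.** *Let $(\Omega,0)$ have finitely many seeds $(D_i,O_i)$, with levels $c_i$. Let $\varepsilon>0$. By removing finitely many further rings contained in $\bigcup O_i$, we can obtain a medium $(\Omega',0)$ with the following property.*

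*For each $i$ it has two seeds $(D_i^\pm,O_i')$, with distinct levels in $(c_i-\varepsilon,c_i+\varepsilon)$. The set $O_i'\Subset O_i$ is a finite union of open rings whose radii satisfy $\sum r^{2-p}<\varepsilon$.*

*Proof.* Each change below is an arbitrarily small tame perturbation. We make it small enough to preserve all current seeds and all strict inequalities between their levels. Steps 1–3 are performed for one seed $(D,O)$ at a time, and change $V$ only inside the original set $O$.

**Step 1: selection.** We can arrange that, at all maximum points of $\Phi$ in $D$, the minimizers have the same profile $|v|^p/\|v\|_p^p$ on $O$.

For small $\delta>0$, maximize
$$\Phi_{(\Omega,V+V')}(\tau)-\frac1{2\delta}\int V'^2\qquad\text{over }\tau\in\overline D,\quad0\le V'\le\mathbf 1_{O\cap\Omega}.$$
Only potentials with $\int V'^2\le C\delta$ compete, and the seed persists for all of these. On this weakly compact set $\Phi$ is upper semicontinuous in $(\tau,V')$, by correction of the moments. So an optimal $V'$ exists.

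Let $\tau$ be any maximum point for this $V'$, with minimizer $v$. By Lemma 7(a), the derivative of $\Phi$ with respect to the potential is $|v|^p/\|v\|_p^p$. Optimality and the bound in (F1) give $V'=\delta|v|^p/\|v\|_p^p$ on $O\cap\Omega$. So the profile does not depend on $\tau$.

**Step 2: localization.** After Step 1, the maximum points are isolated, by Lemmas 7(b) and 8. Choose one, $\tau^0$, with minimizer $v$ and level $c$.

On the meridian curve of $\Gamma$, take points spaced about $1/k$ apart. Around them take rings of radius $k^{-b}$, where $b(2-p)>1$. Let $O_k$ be the union of those rings which are compactly contained in $O\cap\Omega$ and have distance at least $k^{-1/2}$ from the axis. Then $\sum r^{2-p}\to0$ as $k\to\infty$.

Let $\Gamma'$ be a compact part of $\Gamma\cap O$ off the axis. If $\phi=0$ on $\Gamma\cap O_k$, radial integration in meridian discs of radius $C/k$ gives, for large $k$,
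$$\int_{\Gamma'}\phi^2\le C\,\frac{\log k}k\,\|\phi\|_{H^1(Z)}^2 .$$
By Lemma 6, condition (4.4) therefore holds with $O_k$ for large $k$.

Replace $O$ by such an $O_k$. Replace $D$ by a small disc about $\tau^0$, on whose closure all points are good and $\tau^0$ is the only maximum point.

**Step 3: splitting.** Let $\Sigma_t=Z\cap O\cap\{|v|<t^2\}$ and
$$V_t=V+t^{-1-p/2}\,\mathbf 1_{\Sigma_t}.$$
We have $\|V_t-V\|_1\le Ct^{1-p/2}$ and $\int_{B_r}V_t\le Cr^{N-1+(2-p)/4}$. So the perturbation is tame as $t\downarrow0$. Write $\Phi_t$ for its reduced function.

On $\partial D$ we have $\Phi_t<c$ for small $t$. On the diameter $\{\tau_2=\tau_2^0\}$, the competitors $av^+-v^-$ give
$$\Phi_t\le c+Ct^{1+3p/2}=c+o(t^2).$$
We claim that, for some $c'>0$ and all small $t$,
$$\Phi_t\big(\tau^0\pm(0,t)\big)\ge c+c't^2.\tag{4.5}$$

Suppose not. Along a sequence $t\to0$, let $\tilde v_t$ be the corresponding minimizers and $h_t=\tilde v_t-v$. By (4.2), with $U=V-c$,
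$$\frac p2Q_{v,\tilde v_t}(h_t)+t^{-1-p/2}\int_{\Sigma_t}|\tilde v_t|^p\le o(t^2).\tag{4.6}$$
The constraint on $\tau_2$ gives $t\le C\|h_t\|_*$. By Lemmas 6 and 7, $h_t/\|h_t\|_*$ has a weak limit $\phi\ne0$ with $Q_v(\phi)\le0$ and $l_0^v(\phi)=l_1^v(\phi)=0$.

If $t/\|h_t\|_*\to0$, then also $l_2^v(\phi)=0$, contradicting (4.4).

Otherwise $\|h_t\|_*\le Ct$ along a subsequence. Then $Q_{v,\tilde v_t}(h_t)\ge-Ct^2$, and (4.6) yields
$$t^{-2}\int_{\Sigma_t}|h_t/t|^p\le C(t^{1-p/2}+t^p)\to0 .$$
The layer $\Sigma_t$ has thickness comparable to $t^2$, so $\phi=0$ on $\Gamma\cap O$. This again contradicts (4.4), and (4.5) is proved.

Thus the two half-discs $D^\pm$ are seeds. To separate their levels, apply Step 1 to the whole disc $D$. Choose $\delta=\delta(t)\to0$ so small that both half-discs remain seeds. As $t\to0$, all maximum points in $D$ tend to $\tau^0$. By Lemma 7(b), they coincide for small $t$. So the levels of $D^+$ and $D^-$ differ.

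**Step 4: clearing the nodal sets.** For each new seed $(D,O)$ in turn, maximize
$$\Phi_{(\Omega,V')}(\tau)-\delta\int V'\qquad\text{over }\tau\in\overline D,\quad0\le V'\le V.$$
Let $v_\tau$ be the minimizer for $V$. Using it as a competitor shows that near-optimal pairs satisfy $\int(V-V')|v_\tau|^p\le C\delta$. Since $v_\tau\neq0$ almost everywhere and depends continuously on $\tau$, this forces $V'\to V$ in $L^1$ as $\delta\to0$. As in Step 1, the seed persists and an optimal $V'$ exists.

At each maximum point, optimality gives $V'=0$ on $\{|v|^p<\delta\|v\|_p^p\}$. This set is a neighbourhood of the nodal set. Shrink $D$ to a small neighbourhood of the set of maximum points. Then $V'$ vanishes near the nodal set of every minimizer with $\tau\in\overline D$.

Treating the remaining seeds only decreases the potential and moves these nodal sets arbitrarily little. So this property is preserved.

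**Step 5: replacing the potential by holes.** By bounded $L^1$-approximation we may assume that $V$ is continuous. We may also assume that it has compact support in $\Omega\cap\bigcup O_i$, away from the axis and from all the nodal sets in Step 4.

At each point $x_j$ of the lattice $h\mathbb Z^2$ in the meridian half-plane with $V(x_j)>0$, remove the ring of radius $r_j$ given by
$$C_pr_j^{2-p}=V(x_j)h^2 .$$
Here $C_p$ is the $p$-capacity of the unit disc in the plane. We check the classical fact that the resulting media, with zero potential, Gamma-converge to $(\Omega,V)$ as $h\to0$. The rotational weight is continuous and positive on the support of $V$, so we may compute in the plane.

Since $r_j=o(h^2)$, the hole has capacity $(1+o(1))V(x_j)h^2$ in the concentric disc of radius $h^2$. Multiplying a test function by the radial capacitary cutoffs gives the upper bound.

For the lower bound, let $\bar v_j$ be the mean of $v$ on the circle of radius $h^2$. By Jensen's inequality, the energy inside this circle is at least $(1+o(1))V(x_j)h^2|\bar v_j|^p$. If $v_j$ is the mean over the lattice cell, the Sobolev inequality gives
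$$\sum_jh^2|\bar v_j-v_j|^p\le Ch^{2p-2}\|\nabla v\|_p^p .$$
The small discs have total area $o(1)$, so the lower bound follows.

The holes stay away from the relevant nodal sets. Hence the convergence is tame, and all seeds persist. ∎

### 4.5. The limit domain

Apply Steps 4 and 5 to the seed of Lemma 9. This gives a medium $(\Omega_0,0)$ with one seed. Now iterate Proposition 10.

We obtain smooth domains $\Omega_0\supset\Omega_1\supset\cdots$, where $\Omega_n$ has $2^n$ seeds. By Lemma 8, their levels belong to $\sigma_p(\Omega_n)$. Let $\mathcal O_n$ be the union of the open sets $O$ of these seeds. Taking $\varepsilon$ small enough at each stage, we arrange the following.

1. The levels at stage $n$ are interior to $2^n$ disjoint compact intervals. Each interval contains two intervals of the next stage.
2. We have $\mathcal O_{n+1}\Subset\mathcal O_n$ and $\Omega_n\setminus\Omega_{n+1}\subset\mathcal O_n$.
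3. There are Lipschitz functions $0\le\zeta_n\le1$ which vanish near $\overline{\mathcal O_n}$ and tend to $1$ in $W^{1,p}(A)$.

Let $\Omega_\infty=\bigcup_n(\Omega_n\setminus\overline{\mathcal O_n})$. This is an increasing union of open sets, and it is contained in every $\Omega_n$.

Fix a nested branch of intervals, and let $v_n$ be corresponding $L^p$-normalized eigenfunctions of $\Omega_n$. Along a subsequence, the eigenvalues converge to a point $\lambda$ in the intersection of the branch, and $v_n\rightharpoonup v$ in $W_0^{1,p}(A)$. Here $\|v\|_p=1$, and $v$ is bounded by (F1). By (F2), $v$ solves the eigenvalue equation in $\Omega_\infty$.

For $n\ge k$ we have $\zeta_kv_n\in W_0^{1,p}(\Omega_\infty)$. Letting $n\to\infty$ and then $k\to\infty$ gives $v\in W_0^{1,p}(\Omega_\infty)$. Thus $\lambda\in\sigma_p(\Omega_\infty)$.

Different branches give different eigenvalues, so $\sigma_p(\Omega_\infty)$ is uncountable. It is the union of the spectra of the countably many components of $\Omega_\infty$. One component is therefore a bounded domain with uncountable spectrum. This proves Theorem B. ∎

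## 5. Proof of Corollary C

For $p<2$, the smooth domains $\Omega_n$ of §4.5 have $2^n$ distinct eigenvalues in a fixed interval.

For $p>2$, exhaust the domain of Theorem A by smooth subdomains. The barriers (3.3) hold on each subdomain, and each of the minima in Lemma 2 converges along the exhaustion. By that lemma, the subdomains have arbitrarily many distinct eigenvalues below $\lambda+2$.

The LS eigenvalues of a subdomain of $A$ are at least those of $A$, which tend to infinity. So the number of LS eigenvalues below a fixed level is bounded independently of the subdomain. ∎
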